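\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vc}{\operatorname{vec}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\newcommand{\EPR}{\mathrm{EPR}}
\newcommand{\GHZ}{\mathrm{GHZ}}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}

\begin{document}

\title{On Multilinear Principal Components and Reversible Generation of Tripartite Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many copies of a bipartite pure state can be converted reversibly into
Einstein--Podolsky--Rosen (EPR) pairs. Whether finitely many states can
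play this role for three or more parties is a question of Bennett,
Popescu, Rohrlich, Smolin and Thapliyal (2000). Earlier results exclude
particular candidates (Linden et al., 2005; Ac\'in, Vidal and Cirac,
2003; Ishizaka and Plenio, 2005). We show that no finite or countable
set suffices, even for states of three qubits. We exhibit a
one-parameter family of three-qubit states of which any $k$ states can
reversibly generate at most $k$ members. This remains true when
catalysts, sublinear quantum communication and all positive partial
transpose operations are allowed. The method resembles multilinear
principal component analysis (MPCA). A tripartite state is read as a
sample of matrices and fitted by MPCA models, with a penalty on their
dimensionality. Each strength of the penalty gives a monotone, and
together these monotones separate all tensor products of members of the
family.
\end{abstract}

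\section{Introduction}

Reversible conversion is the basis on which pure-state entanglement is
measured. For two parties, $n$ copies of a state with marginal entropy
$S$ bits can be turned into about $nS$ EPR pairs, and recovered from
them, by local operations and classical communication (LOCC), with
vanishing error (Bennett et al., 1996). One state therefore serves as a
unit for all others.

With three parties $A,B,C$, one unit is not enough. There are three
kinds of EPR pair, and there is the Greenberger--Horne--Zeilinger (GHZ)
state $(\ket{000}+\ket{111})/\sqrt2$. Bennett et al.\ (2000) proposed to
look for a \emph{minimal reversible entanglement generating set}
(MREGS), a smallest set of states from which every pure state can be
obtained reversibly in the many-copy limit. If this set were finite,
multipartite entanglement would be described by finitely many numbers.

Linden et al.\ (2005), in work circulated in 1999, showed that the GHZ
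state cannot be traded reversibly for EPR pairs. Their tool was the
relative entropy of entanglement of a two-party marginal, which is
conserved in reversible conversions. Wu and Zhang (2000) found that EPR
and GHZ-type states do not suffice for four parties. Ac\'in, Vidal and
Cirac (2003) proved that the three EPR pairs and the GHZ state do not
suffice for three. Ishizaka and Plenio (2005) turned to the larger class
of positive partial transpose (PPT) operations. They excluded the W
state together with the EPR pairs, and left open the case of the GHZ
state together with the EPR pairs. Reviews are given by Horodecki et
al.\ (2009) and Walter, Gross and Eisert (2016). Vrana (2022)
characterized conversion rates abstractly by additive monotones.
Explicit continuous families of monotones are known for exact conversion
by arbitrary local linear maps (Botero et al., 2026; Vrana and Zuiddam,
2026), but that is a different ordering. To our knowledge, the existence
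of a finite generating set has remained open.

Excluding every finite set calls for infinitely many independent
conserved quantities. We describe them in the language of multilinear
principal component analysis (MPCA), as formulated by Hung et al.\
(2012), following Ye (2005). Conventional PCA turns each data matrix
into a long vector and keeps the spectrum of the covariance. MPCA
confines the data to a Kronecker product of a column space and a row
space, and records how well they are explained \emph{as a function of
the dimensionality} of these spaces. A tripartite pure state is a sample
of matrices $X_i$, with the sample index held by $A$, the rows by $B$
and the columns by $C$. Its marginal entropies depend only on ordinary
spectra. Its MPCA fit is a whole curve, and we show that a suitable
version of this curve is conserved.

Our study is built around the three-qubit states
\begin{equation}\label{model}
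\psi_c=\sqrt{\frac{1+c}{2}}\;\ket{0}_A\otimes\beta_0
+\sqrt{\frac{1-c}{2}}\;\ket{1}_A\otimes\beta_1,\qquad 0<c<1,
\end{equation}
where $\beta_z=(\ket{00}+(-1)^z\ket{11})/\sqrt2$ are Bell states of
$BC$. We prove that there is no nontrivial reversible relation among the
states $\psi_c$, the three EPR pairs and the GHZ state. Consequently,
for three or more parties, every reversible generating set has the
cardinality of the continuum. The result holds for PPT operations, so it
also answers the question left by Ishizaka and Plenio (2005).

Section 2 defines conversion, introduces the penalized MPCA fit and
compares it with the marginal entropies. Section 3 evaluates the fit on
the states (\ref{model}) and derives the main results. Section 4 works
out one example, and Section 5 discusses what remains open. All proofs
are in the Appendix.

\section{Penalized MPCA}

Hilbert spaces are complex and finite-dimensional, and logarithms are
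natural. A unit vector and its density matrix are denoted by the same
letter. We write $S(\omega)=-\tr\omega\log\omega$, and
$D(\omega\|\sigma)=\tr\omega(\log\omega-\log\sigma)$ for a state
$\omega$ and $\sigma\ge0$. The latter is $+\infty$ unless the support of
$\omega$ lies in that of $\sigma$. The operator norm is $\|\cdot\|$ and
the trace norm is $\|\cdot\|_1$. Transposition of the systems held by a
party or set of parties $T$ is denoted by $\Gamma_T$.

\subsection{Conversion and generating sets}

A channel $\Lambda$ is \emph{PPT} if $\Gamma_T\circ\Lambda\circ\Gamma_T$
is completely positive for every set $T$ of parties. This class is
closed under composition and tensor products. It contains every channel
whose Kraus operators are Kronecker products over the parties, because
conjugation by $\Gamma_T$ only replaces some factors by their complex
conjugates. In particular it contains LOCC.

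A \emph{bundle} is a finitely supported function $f\ge0$ on the set of
tripartite pure states. We write bundles as formal sums
$f=\sum_\varphi f(\varphi)\varphi$, and put
$f[n]=\bigotimes_\varphi\varphi^{\otimes\lfloor f(\varphi)n\rfloor}$.
Let $\Omega=\EPR_{AB}\otimes\EPR_{AC}\otimes\EPR_{BC}$. Any given state
can be prepared exactly from finitely many copies of $\Omega$ by
teleportation.

\begin{defn}\label{def.conv}
We write $f\succeq g$ if, for every $\varepsilon>0$ and all sufficiently
large $n$, some PPT channel maps
$f[n]\otimes\Omega^{\otimes\lfloor\varepsilon n\rfloor}$ to a state on
the systems of $g[n]$ with the following property: for each tensor
factor $\varphi$ of $g[n]$, the marginal $\omega$ on that factor
satisfies $\bra\varphi\omega\ket\varphi\ge1-\varepsilon$. We write
$f\sim g$ if $f\succeq g$ and $g\succeq f$.
\end{defn}

The definition is generous on purpose, since our conclusions are
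negative. The copies of $\Omega$ pay for sublinear quantum
communication. The error is measured copy by copy, as in Ferrari et al.\
(2023), and a small error for the whole output implies this condition.
Part (a) below shows that one block length for each accuracy is enough.
Hence the usual notions of asymptotic LOCC conversion all imply
$f\succeq g$.

\begin{prop}\label{prop.rules}
\begin{itemize}
\item[(a)] Let $\mathcal S$ be a finite set containing the supports of
$f$ and $g$. Suppose that for every $\varepsilon>0$ there are a real
$n>0$ and a PPT channel that consumes at most $(f(\varphi)+\varepsilon)n$
copies of each $\varphi\in\mathcal S$ and at most $\varepsilon n$ further
copies of $\Omega$, and returns at least $(g(\varphi)-\varepsilon)n$
systems for each $\varphi\in\mathcal S$, each of fidelity at least
$1-\varepsilon$ with $\varphi$. Then $f\succeq g$.
\item[(b)] The relation $\succeq$ is reflexive and transitive. If
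$f\succeq g$, then $rf\succeq rg$ for $r\ge0$, and
$f+f_0\succeq g+f_0$ for every bundle $f_0$.
\item[(c)] If $f+f_0\succeq g+f_0$ for some bundle $f_0$, then
$f\succeq g$.
\end{itemize}
\end{prop}

\begin{defn}\label{def.gen}
A set $\G$ of pure states \emph{generates} $\psi$ if $\psi+g'\sim g$ for
some bundles $g,g'$ supported in $\G$. It is a \emph{reversible
generating set} if it generates every pure state.
\end{defn}

The original problem has $g'=0$. Allowing $g'\neq0$ lets the generators
act as catalysts as well. For $m$ parties the definitions are the same,
with $\Omega$ consisting of one EPR pair for every two parties.

\subsection{The penalized fit and its lower bounds}

Write a tripartite state as $\sum_i\ket i_A\otimes\vc(X_i)$, where $\vc$
identifies matrices with vectors of $BC$. The noiseless MPCA model of
dimensionality $(K,K)$ is $X_i=V_BU_iV_C^T$, where $V_B$ and $V_C$ have
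$K$ columns. Accordingly, we call a unit vector
\begin{equation}\label{component}
\tau=a\otimes\vc(V_BUV_C^T)
\end{equation}
an \emph{MPCA component of dimensionality $K$}. Linear maps applied mode
by mode send a component to a multiple of a component of the same
dimensionality. This is what makes the model suitable for local
operations.

We fit a state by mixtures of components, charging the price $K^\lambda$
for dimensionality $K$. Since $\|\tau^{\Gamma_B}\|_1$ is the squared sum
of the singular values of $V_BUV_C^T$, every component satisfies
\begin{equation}\label{relax}
\tau^{\Gamma_A}\ge0,\qquad \|\tau^{\Gamma_B}\|_1\le K.
\end{equation}
To cover PPT channels, we keep only these two properties.

\begin{defn}\label{def.fit}
For $0<\lambda<1$, let $\D_\lambda$ be the set of finite sums
$\sigma=\sum_iw_i\tau_i$, where $w_i\ge0$, the $\tau_i$ are states with
$\tau_i^{\Gamma_A}\ge0$, and
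$\sum_iw_i\|\tau_i^{\Gamma_B}\|_1^\lambda\le1$. The \emph{penalized fit}
of a tripartite state $\omega$ is
\[
G_\lambda(\omega)=\inf_{\sigma\in\D_\lambda}D(\omega\|\sigma).
\]
\end{defn}

The definition combines the relative entropy of entanglement (Vedral and
Plenio, 1998), the Schmidt number (Terhal and Horodecki, 2000) and the
partial transpose penalty of Rains (2001). What matters here is that the
exponent $\lambda$ is free.

\begin{prop}\label{prop.mono}
The value $G_\lambda(\omega)$ is finite and nonnegative. Moreover,
$G_\lambda(\Lambda(\omega))\le G_\lambda(\omega)$ for every PPT channel
$\Lambda$, and
$G_\lambda(\omega\otimes\omega')\le G_\lambda(\omega)+G_\lambda(\omega')$.
\end{prop}

Upper bounds on $G_\lambda$ come from exhibiting components. For lower
bounds we need matrices $W$ on $BC$ of which a component of
dimensionality $K$ can explain at most $K^\lambda$. The property must
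also survive tensor products. Complex interpolation supplies such
matrices.

\begin{defn}\label{def.test}
A positive definite matrix $W$ on $BC$ is a \emph{$\lambda$-test} if
$W=M(\lambda)$ for a matrix function $M$ that is bounded and continuous
on the strip $0\le\operatorname{Re}\zeta\le1$, is analytic in its
interior, and satisfies
\begin{equation}\label{boundary}
\|M(\zeta)\|\le1\ \ (\operatorname{Re}\zeta=0),\qquad
\|M(\zeta)^{\Gamma_B}\|\le1\ \ (\operatorname{Re}\zeta=1).
\end{equation}
For such $W$, put
$L(\omega,W)=S(\omega_{BC})-S(\omega)+\tr(\omega_{BC}\log W)$.
\end{defn}

\begin{prop}\label{prop.lower}
Let $\omega$ be a state on $N$ tripartite systems, with marginals
$\omega_1,\dots,\omega_N$. For any $\lambda$-tests $W_1,\dots,W_N$ on
these systems,
\[
G_\lambda(\omega)\ge\sum_{i=1}^NL(\omega_i,W_i).
\]
\end{prop}

The bound involves only one-system marginals, which is why the weak
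error criterion of Definition~\ref{def.conv} does no harm. Its entropy
terms come from an argument of Plenio, Virmani and Papadopoulos (2000).
Witnesses controlled in both norms of (\ref{boundary}) were used by Lami
and Regula (2023) for bipartite mixed states, and the use of an analytic
family follows Stein (1956).

\subsection{Connection with conventional PCA and the marginal entropies}

For a pure state, the marginal on $BC$ is the second moment matrix
$\sum_i\vc(X_i)\vc(X_i)^*$ of conventional PCA, and its entropy equals
that of $A$. The marginals on $B$ and $C$ are $\sum_iX_iX_i^*$ and
$\sum_iX_i^T\bar X_i$, the two kernels of two-directional
two-dimensional PCA. The three marginal entropies therefore summarize
the spectra used by these two methods.

For $\psi_c$, both kernels equal $I/2$. The conventional principal
components are $\beta_0$ and $\beta_1$, with eigenvalues $(1\pm c)/2$.
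Their products over $n$ copies are matrices of full rank $2^n$, so they
are the most expensive components of all. When $\lambda$ is near one,
the fit constructed below uses components of exponentially smaller rank.
Its gain over rank one turns out to be of order
$(1-\lambda)c^{2/(1-\lambda)}$. Different values of $c$ give different
exponential rates, and so the value of $c$ remains visible inside a
tensor product.

\section{Asymptotic properties of the penalized fit}

For a pure state $\varphi$, define
\[
u_\lambda(\varphi)=\lim_{n\to\infty}\frac1nG_\lambda(\varphi^{\otimes n}),
\qquad
\ell_\lambda(\varphi)=\sup_WL(\varphi,W),
\]
where $W$ ranges over the $\lambda$-tests. The limit exists by
subadditivity, and $\ell_\lambda\le u_\lambda$ by
Proposition~\ref{prop.lower}. Both functions are extended linearly to
bundles. We do not claim that $G_\lambda$ is additive, and we never need
to evaluate it on the unknown generators.

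\subsection{Bounds for conversion rates}

\begin{thm}\label{thm.rate}
If $f\succeq g$, then $u_\lambda(f)\ge\ell_\lambda(g)$ for every
$0<\lambda<1$.
\end{thm}

The next theorem shows that the two sides nearly agree on the states of
interest.

\begin{thm}\label{thm.values}
Let $0<\lambda<1$ and $\delta=1-\lambda$.
\begin{itemize}
\item[(a)] For $\EPR_{AB}$, $\EPR_{AC}$ and $\GHZ$ we have
$\ell_\lambda=u_\lambda=\log2$. For $\EPR_{BC}$ we have
$\ell_\lambda=u_\lambda=\lambda\log2$.
\item[(b)] For $0<c<1$, put $\xi=c^{2/\delta}$ and
$R=\xi^2/\{c^2(1-c^2)\}$. Then
\begin{equation}\label{twosided}
\log2-2\delta\xi-4R\ \le\ \ell_\lambda(\psi_c)\ \le\ u_\lambda(\psi_c)\
\le\ \log2-\delta\xi+R.
\end{equation}
\end{itemize}
\end{thm}

For fixed $c$ we have $R=o(\delta\xi)$ as $\delta\to0$. Thus
(\ref{twosided}) determines the deficit from $\log 2$ up to a factor
tending to two. The upper bound uses only genuine MPCA components,
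supported on Hamming spheres. The underlying trade-off between support
size and Fourier mass on the hypercube is the one studied by Polyanskiy
and Samorodnitsky (2019).

Let $\mathcal F$ consist of the states $\psi_c$, $0<c<1$, the three EPR
pairs and the GHZ state. Write $|f|=\sum_\varphi f(\varphi)$.

\begin{lem}\label{lem.sep}
Let $f$ and $g$ be bundles with disjoint supports in $\mathcal F$.
Suppose that $u_\lambda(f)\ge\ell_\lambda(g)$ and
$u_\lambda(g)\ge\ell_\lambda(f)$ for all $0<\lambda<1$. Then $|f|=|g|$,
and neither bundle contains $\EPR_{BC}$ or any $\psi_c$.
\end{lem}

\subsection{Asymptotic irreversibility}

We can now state the main result.

\begin{thm}\label{thm.main}
If $f$ and $g$ are bundles supported in $\mathcal F$ and $f\sim g$, then
$f=g$.
\end{thm}

In particular, no $\psi_c$ is generated by the EPR pairs and the GHZ
state, even under PPT operations. Linear algebra turns
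Theorem~\ref{thm.main} into a statement about arbitrary generators.

\begin{cor}\label{cor.mregs}
A set $\G$ of tripartite pure states, of any finite dimensions,
generates at most $|\G|$ members of $\mathcal F$. For every $m\ge3$,
every reversible generating set for $m$ parties has the cardinality of
the continuum. In particular, there is no finite or countable MREGS,
either under LOCC or under PPT operations.
\end{cor}

Both the number of parties and the size of the states (\ref{model}) are
the smallest possible. The loss also cannot be made arbitrarily small by
choosing a fixed number of very large generators. Define the
\emph{round-trip efficiency} of $\G$ for $\psi$ as the supremum of all
$r\ge0$ such that $\psi\succeq g\succeq r\psi$ for some bundle $g$
supported in $\G$.

\begin{cor}\label{cor.loss}
For distinct $c_0,\dots,c_k\in(0,1)$ there is an $\varepsilon>0$ with the
following property. Every set of at most $k$ tripartite pure states has
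round-trip efficiency at most $1-\varepsilon$ for at least one of
$\psi_{c_0},\dots,\psi_{c_k}$.
\end{cor}

\section{Numerical illustration: the state $\psi_{1/2}$}

Let $h\approx0.8113$ be the binary entropy of $1/4$ in bits. We compare
$\psi_{1/2}$ with the bundle
\[
f=h\cdot\GHZ+(1-h)\cdot\EPR_{BC}.
\]
The two have the same three marginal entropies. They also have the same
relative entropy of entanglement $E_R$ between $B$ and $C$, by the known
formula for maximally correlated states (Rains, 2001). Take
$\lambda=2/3$. Then $\xi=1/64$ and $R=1/768$, and (\ref{twosided})
becomes
\[
\log2-\frac1{64}\le\ell_{2/3}(\psi_{1/2})\le u_{2/3}(\psi_{1/2})
\le\log2-\frac1{256}.
\]
The comparison is shown in Table~\ref{t1}.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|ccccc|}\hline
 & $S(A)$ & $S(B)$ & $S(C)$ & $E_R(B{:}C)$ & $\ell_{2/3}$ and $u_{2/3}$\\ \hline
$\psi_{1/2}$ & 0.811 & 1 & 1 & 0.189 & in $[0.977,\,0.995]$\\
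$f$ & 0.811 & 1 & 1 & 0.189 & 0.937\\ \hline
\end{tabular}
\caption{\label{t1}\sf Conserved quantities, in bits per copy. Only the
last column separates the two rows.}
\end{center}
\end{table}

By Theorem~\ref{thm.rate}, $f\succeq r\psi_{1/2}$ forces $r<0.959$. If
the supply of GHZ states is kept at $h$ per copy, then producing
$\psi_{1/2}$ takes at least $0.249$ pairs $\EPR_{BC}$ per copy. The
entropy balance asks for only $0.189$.

\section{Concluding discussion}

The marginal entropies of a tripartite state are read from three
spectra. Keeping the matrix structure and varying the dimensionality of
the fit, as MPCA does, gives a continuum of further constraints. They
show that three qubits already carry a continuum of independent kinds of
asymptotic entanglement.

Some questions remain. Our bundles are finite combinations, as in the
original problem, and we have not treated infinite series of generators.
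The constant in Corollary~\ref{cor.loss} depends on $c_0,\dots,c_k$, and
hence on $k$. We do not know whether larger and larger finite sets can
bring the round-trip efficiency close to one for all states at once.
Finally, Theorem~\ref{thm.rate} is only a necessary condition, and it
does not determine the optimal conversion rates.

\section*{References}

\begin{description}
\item Ac\'in, A., Vidal, G. and Cirac, J. I. (2003). On the structure of a reversible entanglement generating set for tripartite states. {\it Quantum Information and Computation}, 3, 55--63.
\item Bennett, C. H., Bernstein, H. J., Popescu, S. and Schumacher, B. (1996). Concentrating partial entanglement by local operations. {\it Physical Review A}, 53, 2046--2052.
\item Bennett, C. H., Popescu, S., Rohrlich, D., Smolin, J. A. and Thapliyal, A. V. (2000). Exact and asymptotic measures of multipartite pure-state entanglement. {\it Physical Review A}, 63, 012307.
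\item Berta, M., Fawzi, O. and Tomamichel, M. (2017). On variational expressions for quantum relative entropies. {\it Letters in Mathematical Physics}, 107, 2239--2265.
\item Botero, A., Christandl, M., Fraser, T. C., Leigh, I. and Nieuwboer, H. (2026). On quantum functionals for higher-order tensors. arXiv:2604.18283.
\item Ferrari, G., Lami, L., Theurer, T. and Plenio, M. B. (2023). Asymptotic state transformations of continuous variable resources. {\it Communications in Mathematical Physics}, 398, 291--351.
\item Horodecki, R., Horodecki, P., Horodecki, M. and Horodecki, K. (2009). Quantum entanglement. {\it Reviews of Modern Physics}, 81, 865--942.
\item Hung, H., Wu, P.-S., Tu, I-P. and Huang, S.-Y. (2012). On multilinear principal component analysis of order-two tensors. {\it Biometrika}, 99, 569--583.
\item Ishizaka, S. and Plenio, M. B. (2005). Multiparticle entanglement under asymptotic positive-partial-transpose-preserving operations. {\it Physical Review A}, 72, 042325.
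\item Lami, L. and Regula, B. (2023). No second law of entanglement manipulation after all. {\it Nature Physics}, 19, 184--189.
\item Linden, N., Popescu, S., Schumacher, B. and Westmoreland, M. (2005). Reversibility of local transformations of multiparticle entanglement. {\it Quantum Information Processing}, 4, 241--250.
\item Plenio, M. B., Virmani, S. and Papadopoulos, P. (2000). Operator monotones, the reduction criterion and the relative entropy. {\it Journal of Physics A}, 33, L193--L197.
\item Polyanskiy, Y. and Samorodnitsky, A. (2019). Improved log-Sobolev inequalities, hypercontractivity and uncertainty principle on the hypercube. {\it Journal of Functional Analysis}, 277, 108280.
\item Rains, E. M. (2001). A semidefinite program for distillable entanglement. {\it IEEE Transactions on Information Theory}, 47, 2921--2933.
\item Stein, E. M. (1956). Interpolation of linear operators. {\it Transactions of the American Mathematical Society}, 83, 482--492.
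\item Terhal, B. M. and Horodecki, P. (2000). Schmidt number for density matrices. {\it Physical Review A}, 61, 040301.
\item Vedral, V. and Plenio, M. B. (1998). Entanglement measures and purification procedures. {\it Physical Review A}, 57, 1619--1633.
\item Vrana, P. (2022). Asymptotic continuity of additive entanglement measures. {\it IEEE Transactions on Information Theory}, 68, 3208--3217.
\item Vrana, P. and Zuiddam, J. (2026). The asymptotic spectrum of tensors is connected. arXiv:2611.34664.
\item Walter, M., Gross, D. and Eisert, J. (2016). Multi-partite entanglement. arXiv:1612.02437.
\item Wilde, M. M. (2017). {\it Quantum Information Theory}, 2nd ed. Cambridge University Press.
\item Wu, S. and Zhang, Y. (2000). Multipartite pure-state entanglement and the generalized Greenberger--Horne--Zeilinger states. {\it Physical Review A}, 63, 012308.
\item Ye, J. (2005). Generalized low rank approximations of matrices. {\it Machine Learning}, 61, 167--191.
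\end{description}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}\setcounter{equation}{0}

We use the following standard facts. See Wilde (2017) for (F1)--(F3),
and Berta, Fawzi and Tomamichel (2017) for (F4).
\begin{itemize}
\item[(F1)] A channel $\Lambda$ does not increase the trace norm of a
Hermitian matrix, and
$D(\Lambda(\omega)\|\Lambda(\sigma))\le D(\omega\|\sigma)$. If
$0\le\sigma\le\sigma'$, then $D(\omega\|\sigma')\le D(\omega\|\sigma)$.
\item[(F2)] If $\bra\varphi\omega\ket\varphi\ge1-\varepsilon$, then
$\frac12\|\omega-\varphi\|_1\le\sqrt\varepsilon$.
\item[(F3)] The conditional entropy $S(A|E)=S(AE)-S(E)$ satisfies
$S(A_1\cdots A_N|E_1\cdots E_N)\le\sum_iS(A_i|E_i)$.
\item[(F4)] For a state $\rho$, a nonzero $\sigma\ge0$ and $W>0$, we have
$D(\rho\|\sigma)\ge\tr(\rho\log W)-\log\tr(\sigma W)$.
\item[(F5)] (Three-lines theorem.) Let $F$ be bounded and continuous on
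$0\le\operatorname{Re}\zeta\le1$ and analytic inside. If $|F|\le1$ on
the left boundary and $|F|\le K$ on the right boundary, then
$|F(\lambda)|\le K^\lambda$ for $0<\lambda<1$.
\end{itemize}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop.rules}}]
(a) Fix $\varepsilon$ and the corresponding channel. To convert $f[N]$
into $g[N]$, run the channel $\lfloor N/n\rfloor$ times in parallel. For
each $\varphi\in\mathcal S$, at most $\varepsilon N+1$ input copies and
at most $\varepsilon N+g(\varphi)n$ output copies are missing. Prepare
them exactly by teleportation, and discard any surplus. For large $N$,
the total number of copies of $\Omega$ used is at most $C\varepsilon N$,
where $C$ depends only on $\mathcal S$. Every output has fidelity at
least $1-\varepsilon$. Since $\varepsilon$ is arbitrary, $f\succeq g$.

(b) Reflexivity is clear. Scaling by $r>0$ follows from (a) on replacing
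$n$ by $n/r$, and $r=0$ is trivial. Adding $f_0$ follows from (a) on
acting with the identity on the extra systems.

For transitivity, suppose that $f\succeq g\succeq g'$, and fix
$\varepsilon>0$. Choose $n\ge1/\varepsilon$ and a channel $\Lambda_2$ for
$g\succeq g'$ with block length $n$ and accuracy $\varepsilon$. Let $k$
be the number of factors in $g[n]$, and choose
$0<\varepsilon'\le\varepsilon$ with $k\varepsilon'\le\varepsilon^2$. For
large $N$, take a channel for $f\succeq g$ with block length $Nn$ and
accuracy $\varepsilon'$. Its output contains $N$ disjoint groups of
systems of the shape $g[n]$. The projectors onto the $k$ targets in a
group commute, so the union bound shows that the group has fidelity at
least $1-k\varepsilon'$ with $g[n]$. Apply $\Lambda_2$ to each group,
with fresh copies of $\Omega$. By (F1) and (F2), every final output has
fidelity at least $1-2\varepsilon$. At most $2\varepsilon Nn$ copies of
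$\Omega$ are used, and there are at least $(g'(\varphi)-\varepsilon)Nn$
outputs for each $\varphi$. By (a), $f\succeq g'$.

(c) Using (b) to convert one summand $f$ at a time, we get
$Nf+f_0\succeq Ng+f_0$ for every integer $N\ge1$. Rescaling and
discarding give $f+f_0/N\succeq g$. As $N$ is arbitrary, (a) yields
$f\succeq g$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop.mono}}]
Every state has $\|\tau^{\Gamma_B}\|_1\ge1$. Hence $\tr\sigma\le1$ on
$\D_\lambda$, and $G_\lambda\ge0$. The maximally mixed state lies in$\D_\lambda$, so $G_\lambda$ is finite.

For a PPT channel $\Lambda$, the maps
$\Lambda_T=\Gamma_T\circ\Lambda\circ\Gamma_T$ are channels, and
$\Lambda(\tau)^{\Gamma_T}=\Lambda_T(\tau^{\Gamma_T})$. Thus
$\tau^{\Gamma_A}\ge0$ implies $\Lambda(\tau)^{\Gamma_A}\ge0$, and
$\|\Lambda(\tau)^{\Gamma_B}\|_1\le\|\tau^{\Gamma_B}\|_1$. It follows that
$\Lambda$ maps $\D_\lambda$ into $\D_\lambda$, and (F1) gives
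monotonicity.

Finally, the trace norm is multiplicative, so
$\sigma\otimes\sigma'\in\D_\lambda$ whenever $\sigma,\sigma'\in\D_\lambda$.
Relative entropy is additive on tensor products, which gives
subadditivity.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop.lower}}]
Let $M_i$ be the function associated with $W_i$, and put
$M=\bigotimes_iM_i$ and $W=\bigotimes_iW_i$. The operator norm is
multiplicative, so $M$ satisfies (\ref{boundary}). For a state $\tau$,
consider $F(\zeta)=\tr\{\tau_{BC}M(\zeta)\}$. On the left boundary,
$|F|\le1$. On the right boundary,
\[
|F(\zeta)|=\big|\tr\{\tau_{BC}^{\Gamma_B}M(\zeta)^{\Gamma_B}\}\big|
\le\|\tau_{BC}^{\Gamma_B}\|_1\le\|\tau^{\Gamma_B}\|_1.
\]
By (F5), $\tr(\tau_{BC}W)\le\|\tau^{\Gamma_B}\|_1^\lambda$. Summing over
the terms of $\sigma$ gives
\begin{equation}\label{a.test}
\tr(\sigma_{BC}W)\le1\qquad\text{for all }\sigma\in\D_\lambda.
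\end{equation}

Next, the map $Y\mapsto\tr(Y)I-Y^T$ is completely positive, with Kraus
operators $\ket i\bra j-\ket j\bra i$, $i<j$. Applying it to the $A$
part of $\sigma^{\Gamma_A}\ge0$ gives the reduction criterion
$\sigma\le I_A\otimes\sigma_{BC}$. By (F1), (F4) and (\ref{a.test}),
\begin{align*}
D(\omega\|\sigma)&\ge D(\omega\|I_A\otimes\sigma_{BC})
=S(\omega_{BC})-S(\omega)+D(\omega_{BC}\|\sigma_{BC})\\
&\ge S(\omega_{BC})-S(\omega)+\tr(\omega_{BC}\log W).
\end{align*}
The last term equals $\sum_i\tr\{(\omega_i)_{BC}\log W_i\}$. By (F3) with
$E_i=B_iC_i$, the first two terms together are at least
$\sum_i\{S((\omega_i)_{BC})-S(\omega_i)\}$. Taking the infimum over
$\sigma$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.rate}}]
Fix a $\lambda$-test $W_\varphi$ for each $\varphi$ in the support of
$g$. Fix $\varepsilon>0$, and let $\omega^{(n)}$ be the output in
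Definition~\ref{def.conv}. By Proposition~\ref{prop.mono},
\[
G_\lambda(\omega^{(n)})\le\sum_\varphi
G_\lambda\big(\varphi^{\otimes\lfloor f(\varphi)n\rfloor}\big)
+\varepsilon nG_\lambda(\Omega).
\]
Each $L(\cdot,W_\varphi)$ is a continuous function on the states of a
fixed finite-dimensional system. By (F2) and
Proposition~\ref{prop.lower}, there is therefore a number
$\theta(\varepsilon)$, independent of $n$ and tending to zero with
$\varepsilon$, such that
\[
G_\lambda(\omega^{(n)})\ge\sum_\varphi\lfloor g(\varphi)n\rfloor
\{L(\varphi,W_\varphi)-\theta(\varepsilon)\}.
\]
Divide by $n$, let $n\to\infty$, and then let $\varepsilon\to0$. This
gives $u_\lambda(f)\ge\sum_\varphi g(\varphi)L(\varphi,W_\varphi)$. Now
take the supremum over the tests.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.values}}]
We start with an observation. Suppose that $M$ meets all requirements of
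Definition~\ref{def.test}, except that $M(\lambda)$ is only positive
semidefinite, with support containing that of $\varphi_{BC}$. For
$0<\gamma<1$, the function $(1-\gamma)M+\gamma I$ defines a
$\lambda$-test. Letting $\gamma\to0$ gives
\begin{equation}\label{a.psd}
\ell_\lambda(\varphi)\ge S(\varphi_{BC})+\tr\{\varphi_{BC}\log M(\lambda)\}.
\end{equation}

(a) For $\EPR_{AB}$, $\EPR_{AC}$ and $\GHZ$, let $\sigma$ be the diagonal
part of $\varphi$ in the computational basis. It is a mixture of
components of dimensionality one, and $D(\varphi\|\sigma)=\log2$. So
$u_\lambda\le\log2$. The test $W=I$ gives
$\ell_\lambda\ge S(\varphi_{BC})=\log2$.

For $\varphi=\EPR_{BC}$, the choice $\sigma=2^{-\lambda}\varphi$ gives
$u_\lambda\le\lambda\log2$. The partial transpose of $\pr{\beta_0}$ has
norm $1/2$, so $M(\zeta)=2^\zeta\pr{\beta_0}$ satisfies
(\ref{boundary}). Then (\ref{a.psd}) gives
$\ell_\lambda\ge\lambda\log2$.

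\medskip
(b) \emph{Upper bound.} Put $p=2/(1+\lambda)$ and $s=\xi/c$. Then
$2/p=2-\delta$ and $p(2/\delta-1)=2/\delta$. Also $0<\xi<c^2$. Hence
\begin{equation}\label{a.s}
0<s<c,\qquad s^p=\xi=cs.
\end{equation}
Define a vector of $BC$ by
\[
v=\frac{\ket{00}+s\ket{11}}{(1+s^p)^{1/p}}=q_0\beta_0+q_1\beta_1,\qquad
q_0=\frac{1+s}{\sqrt2\,(1+s^p)^{1/p}},\quad
q_1=\frac{1-s}{\sqrt2\,(1+s^p)^{1/p}}.
\]
Let $|x|$ be the Hamming weight of $x\in\{0,1\}^n$, and let
$K_k=\binom nk$. Then $v^{\otimes n}=\sum_{k=0}^nv_k$, where
\[
v_k=(1+s^p)^{-n/p}s^k\sum_{|x|=k}\ket x_B\ket x_C.
\]
As a matrix, $v_k$ has rank $K_k$. The numbers
$\pi_k=K_ks^{pk}/(1+s^p)^n$ sum to one. Since $1+\lambda=2/p>1$,
\begin{equation}\label{a.price}
\sum_k\|v_k\|^2K_k^\lambda=\sum_k\pi_k^{2/p}\le1.
\end{equation}

Put $a_j=K_j^{-1/2}\sum_{|z|=j}\ket z_A$ for $0\le j\le n$. For
$t\in\{0,1\}^n$, let
$U_t=\mathsf Z^t_A\otimes\mathsf X^t_B\otimes\mathsf X^t_C$, where
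$\mathsf X^t$ and $\mathsf Z^t$ apply the Pauli matrices $\mathsf X$ and
$\mathsf Z$ at the positions $i$ with $t_i=1$. Define
$\mathcal T(Y)=2^{-n}\sum_tU_tYU_t^*$ and
\[
\sigma=\frac1{n+1}\sum_{j=0}^n\sum_{k=0}^n
\mathcal T\big(\pr{a_j}\otimes\pr{v_k}\big).
\]
Each $U_t(a_j\otimes v_k)$ is $\|v_k\|$ times an MPCA component of
dimensionality $K_k$. By (\ref{relax}) and (\ref{a.price}),
$\sigma\in\D_\lambda$.

We now bound $\sigma$ from below. By the Cauchy--Schwarz inequality,
\[
\sum_k\pr{v_k}\ge\frac1{n+1}\pr{v^{\otimes n}}.
\]
The $U_t$ commute, and $\mathcal T$ is the pinching onto their joint
eigenspaces. Hence $\mathcal T(Y)\ge P_0YP_0$ for $Y\ge0$, where $P_0$
projects onto the vectors fixed by all $U_t$. Write
$\beta_z=\bigotimes_i\beta_{z_i}$. Then $U_t$ multiplies
$\ket z\otimes\beta_{z'}$ by $(-1)^{t\cdot(z+z')}$. Therefore
\[
P_0(a_j\otimes v^{\otimes n})=q_0^{n-j}q_1^j\,e_j,\qquad
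e_j=K_j^{-1/2}\sum_{|z|=j}\ket z\otimes\beta_z,
\]
and consequently
\begin{equation}\label{a.sigma}
\sigma\ge\frac1{(n+1)^2}\sum_{j=0}^nq_0^{2(n-j)}q_1^{2j}\,\pr{e_j}.
\end{equation}
The $e_j$ are orthonormal. By (\ref{model}),
$\psi_c^{\otimes n}=\sum_j\sqrt{P_j}\,e_j$, where $(P_j)$ is the binomial
distribution with mean $n(1-c)/2$. Thus (F1) and (\ref{a.sigma}) give
\[
G_\lambda(\psi_c^{\otimes n})\le2\log(n+1)-n(1+c)\log q_0-n(1-c)\log q_1.
\]
Divide by $n$, take the limit and use (\ref{a.s}):
\begin{align*}
u_\lambda(\psi_c)&\le\log2+\frac2p\log(1+s^p)
-c\log\frac{1+s}{1-s}-\log(1-s^2)\\
&\le\log2+(2-\delta)\xi-2cs+\frac{s^2}{1-s^2}
\ \le\ \log2-\delta\xi+R.
\end{align*}

\emph{Lower bound.} Define $\kappa>0$ by $e^{-\kappa\delta}=c$, so that
$e^{-2\kappa}=\xi$. Put
\[
b(\zeta)=\frac{\sinh(\kappa\zeta)}{\cosh\kappa},\qquad
\eta=\frac12\log\Big(1+\frac1{\cosh^2\kappa}\Big)\le2\xi.
\]
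With $\Pi=\pr{00}+\pr{11}$ and $J=\ket{00}\bra{11}+\ket{11}\bra{00}$, let
\[
M(\zeta)=e^{-\eta(1-\zeta)}\{\Pi+b(\zeta)J\}.
\]
This function is entire, and it is bounded on the strip. The matrix in
braces has the eigenvalues $1+b(\zeta)$ and $1-b(\zeta)$ on $\beta_0$ and
$\beta_1$, and vanishes on their orthogonal complement.

If $\operatorname{Re}\zeta=0$, then $b(\zeta)$ is purely imaginary and
$|b(\zeta)|\le1/\cosh\kappa$. Hence $|1\pm b(\zeta)|\le e^\eta$ and
$\|M(\zeta)\|\le1$.

If $\zeta=1+iy$, the scalar factor has modulus one, and
\[
|\sinh(\kappa\zeta)|^2=\sinh^2\kappa+\sin^2(\kappa y)\le\cosh^2\kappa,
\]
so $|b(\zeta)|\le1$. The matrices $\Pi^{\Gamma_B}=\Pi$ and
$J^{\Gamma_B}=\ket{10}\bra{01}+\ket{01}\bra{10}$ have norm one and
orthogonal supports. Hence $\|M(\zeta)^{\Gamma_B}\|\le1$, and
(\ref{boundary}) holds.

At $\zeta=\lambda$ we have $b:=b(\lambda)=(c-\xi/c)/(1+\xi)$. Thus
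\[
0<b<c,\qquad c-b=\frac{c\xi+\xi/c}{1+\xi}\le\frac{2\xi}{c}.
\]
The marginal of $\psi_c$ on $BC$ has the eigenvalues $(1\pm c)/2$ on
$\beta_0$ and $\beta_1$. By (\ref{a.psd}),
\[
\ell_\lambda(\psi_c)\ge\log2-\eta\delta
-\Big\{\frac{1+c}2\log\frac{1+c}{1+b}+\frac{1-c}2\log\frac{1-c}{1-b}\Big\}.
\]
Using $\log y\le y-1$ in both terms, the expression in braces is at most
$(c-b)^2/(1-b^2)\le4R$. Since $\eta\le2\xi$, the lower bound in
(\ref{twosided}) follows.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem.sep}}]
Let $\delta=1-\lambda\to0$. By Theorem~\ref{thm.values}, both
$u_\lambda(f)$ and $\ell_\lambda(f)$ equal
\[
\{|f|-\delta f(\EPR_{BC})\}\log2+o(\delta),
\]
and the same holds for $g$. The two assumed inequalities first give
$|f|=|g|$, and then $f(\EPR_{BC})=g(\EPR_{BC})$. As the supports are
disjoint, this common value is zero.

Suppose that some $\psi_c$ occurs in $f$ or $g$, and let $c$ be the
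largest such parameter. By symmetry we may assume that $\psi_c$ occurs
in $f$. Then every $\psi_{c'}$ occurring in $g$ has $c'<c$. For all
sufficiently small $\delta$, Theorem~\ref{thm.values} gives
\begin{align*}
u_\lambda(f)&\le|f|\log2-\tfrac12f(\psi_c)\,\delta c^{2/\delta},\\
\ell_\lambda(g)&\ge|g|\log2-3\sum_{c'<c}g(\psi_{c'})\,\delta(c')^{2/\delta}.
\end{align*}
Since $u_\lambda(f)\ge\ell_\lambda(g)$ and $|f|=|g|$, we obtain
\[
f(\psi_c)\le6\sum_{c'<c}g(\psi_{c'})(c'/c)^{2/\delta}.
\]
The sum is finite and tends to zero with $\delta$. This contradicts
$f(\psi_c)>0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.main}}]
By Proposition~\ref{prop.rules}(c), we may subtract the pointwise
minimum of $f$ and $g$ from both. So assume that the supports are
disjoint; we must show that $f=g=0$. By Theorem~\ref{thm.rate} and
Lemma~\ref{lem.sep}, neither bundle contains $\EPR_{BC}$ or any
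$\psi_c$, and $|f|=|g|$.

Both bundles are now supported on EPR pairs and the GHZ state. This set
of states and the relation $\sim$ are invariant under permutations of
the parties. Applying the lemma after permuting the parties excludes
$\EPR_{AB}$ and $\EPR_{AC}$ as well. Only the GHZ state remains. It has
the same weight in $f$ and $g$, so by disjointness that weight is zero.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor.mregs}}]
Consider the real vector space of finitely supported functions on the
set of tripartite pure states. By Proposition~\ref{prop.rules}(b), the
set $\mathcal N=\{f-g:f\sim g\}$ is a linear subspace.

We claim that the members of $\mathcal F$ are linearly independent modulo
$\mathcal N$. Write a linear combination of them as $f-g$, with bundles
$f,g$ supported in $\mathcal F$. Suppose that $f-g=f'-g'$ with
$f'\sim g'$. Then $f+g'=g+f'\sim g+g'$, so $f\sim g$ by
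Proposition~\ref{prop.rules}(c). Theorem~\ref{thm.main} gives $f=g$,
which proves the claim.

If $\G$ generates $\psi$, then $\psi$ lies in the span of $\G$ modulo
$\mathcal N$. That span has dimension at most $|\G|$, so it contains at
most $|\G|$ members of $\mathcal F$. A generating set for three parties
therefore has at least the cardinality of the continuum. This is also
the cardinality of the set of all finite-dimensional pure states.

For $m>3$, let the first three parties hold $\psi_c$, and regard parties
$3,\dots,m$ as the single party $C$. An $m$-party PPT channel becomes a
tripartite PPT channel. The $m$-party version of $\Omega$ can be
prepared from $m-2$ copies of the tripartite one. Hence an $m$-party
generating set yields a tripartite set, of no larger cardinality, that
generates every $\psi_c$. Finally, a generating set under LOCC is also
one under PPT operations.
\end{proof}

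\begin{proof}[\textbf{Proof of Corollary~\ref{cor.loss}}]
Suppose that the assertion fails. Then for every integer $N\ge2$ there
are bundles $g_0,\dots,g_k$, supported in a common set of at most $k$
states, such that
\[
\psi_{c_j}\succeq g_j\succeq(1-1/N)\psi_{c_j},\qquad j=0,\dots,k.
\]
The $g_j$ are linearly dependent. So there are numbers
$\alpha_j,\alpha_j'\ge0$ with $\alpha_j\alpha_j'=0$,
$\sum_j(\alpha_j+\alpha_j')=1$ and
$\sum_j\alpha_jg_j=\sum_j\alpha_j'g_j$. Put
$f_N=\sum_j\alpha_j\psi_{c_j}$ and $f_N'=\sum_j\alpha_j'\psi_{c_j}$. By
Proposition~\ref{prop.rules}(b), $f_N\succeq(1-1/N)f_N'$ and
$f_N'\succeq(1-1/N)f_N$. Theorem~\ref{thm.rate} then gives, for every
$\lambda$,
\[
u_\lambda(f_N)\ge(1-1/N)\ell_\lambda(f_N'),\qquad
u_\lambda(f_N')\ge(1-1/N)\ell_\lambda(f_N).
\]
Along a subsequence the coefficients converge. The limits $f$ and $f'$
have disjoint supports in $\{\psi_{c_0},\dots,\psi_{c_k}\}$, satisfy
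$|f|+|f'|=1$, and meet the hypotheses of Lemma~\ref{lem.sep}. The lemma
forces $f=f'=0$, a contradiction.
\end{proof}

\end{document}
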